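\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\chr}{\operatorname{char}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainth}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Attracting and repelling cycles]{Attracting and repelling cycles of
non-archimedean rational functions in any characteristic}
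\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a rational function of degree $d>1$ over a complete and
algebraically closed non-archimedean field $K$ of any characteristic.
We prove a conjecture of Rivera-Letelier: if an attracting cycle of $f$
attracts no critical point, then $f$ has infinitely many attracting cycles.
Hence the number of attracting cycles is infinite or at most $2d-2$.
We also obtain an a priori bound which determines the Lipschitz constants of
all iterates of $f$ from its multipliers, up to a bounded factor.
This settles Hsia's repelling density conjecture in every characteristic.
It holds in degree $d$ if and only if $d(d-1)\neq 0$ in $K$, and it fails
exactly for the functions having one or two repelling periodic points.
\end{abstract}

\subjclass[2020]{Primary 37P50; Secondary 37P40, 11S82}
\keywords{a priori bound, attracting cycle, inseparable periodic point,
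repelling density, positive characteristic, Berkovich projective line}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $K$ is an algebraically closed field, of arbitrary characteristic,
carrying a non-trivial non-archimedean absolute value $|\cdot|$ for which it is
complete. A rational function $f\in K(z)$ of degree $d>1$ acts on the classical
projective line $\bP^1=\bP^1(K)$ and on the Berkovich projective line $\sP^1$.
The support of its equilibrium measure $\mu_f$ is the Berkovich Julia set
$\sJ(f)$. The \emph{classical} Julia set $J(f):=\sJ(f)\cap\bP^1$ is the locus
where the iterates $f^n$ are not equicontinuous for the chordal metric $[z,w]$
(see \cite{BR10,Benedetto19,FR10}). Unless we say otherwise, cycles and critical
points are taken in $\bP^1$. A cycle of multiplier $\lambda$ is
\emph{attracting} if $|\lambda|<1$ and \emph{repelling} if $|\lambda|>1$.

Over $\bC$, Fatou and Julia showed that every attracting cycle attracts a
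critical point, and that repelling cycles are dense in the Julia set.
If the residue field of $K$ has positive characteristic, then $f^n$ need not have
inverse branches on a disk free of critical values, and $f$ can have infinitely
many attracting cycles. We determine what remains of the two theorems over $K$.

\subsection{Attracting cycles and critical points}

The \emph{immediate basin} of an attracting cycle is the union of those
components of its basin in $\sP^1$ which meet the cycle. It may contain no
critical point, as for the fixed point $1$ of $z^p$ over $\bC_p$.
Rivera-Letelier \cite{RL03} showed over $\bC_p$ that the number of attracting
cycles is infinite or at most $3d-3$. He conjectured that an attracting cycle can
fail to attract a critical point only if there are infinitely many attracting
cycles, which would give the optimal bound $2d-2$. The conjecture is restated in
\cite[Conjecture 1.5]{RL26}. It is pointed out there that it suffices to find an
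inseparable periodic point on the boundary of each immediate basin of Cantor type
without critical points. Here a type II point of $\sP^1$ fixed by $f^n$ is
\emph{inseparable} if the reduction of $f^n$ is inseparable in a coordinate making
it the Gauss point.

Our first result proves this conjecture, under a weaker hypothesis.
We write $\deg_cf$ for the local degree of $f$ at $c$.

\begin{mainth}\label{th:attracting}
Let $f\in K(z)$ be of degree $d>1$, and have an attracting cycle of non-zero
multiplier. Suppose that every critical point $c$ in its immediate basin,
if there is any, is preperiodic and satisfies $\deg_cf\neq 0$ in $K$.
Then the boundary of this immediate basin contains an inseparable periodic point,
and $f$ has infinitely many attracting cycles.

In particular, for every $f\in K(z)$ of degree $d>1$, the number of attracting
cycles of $f$ is either infinite or at most $2d-2$.
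\end{mainth}

So if $\chr K=0$ and $f$ has finitely many attracting cycles, then each of those
with non-zero multiplier attracts an infinite critical orbit.
Benedetto--Ingram--Jones--Levy \cite{BIJL14} and Rivera-Letelier \cite{RL26}
obtained such an orbit under the different assumption that the multiplier is
small enough.

\subsection{An a priori bound of the expansion of $f$}

For $h\in K(z)$, let $h^\#(z):=\lim_{w\to z}[h(w),h(z)]/[w,z]$ be the chordal
derivative, and $\Lip(h)$ the least Lipschitz constant of $h$ on $(\bP^1,[z,w])$.
At a fixed point of $h$, $h^\#$ is the absolute value of the multiplier. Set
\begin{gather*}
 \Lambda(f):=\sup\bigl(\{1\}\cup
 \{(f^m)^\#(z)^{1/m}:m\in\bN,\ z\in\bP^1,\ f^m(z)=z\}\bigr).
\end{gather*}

\begin{mainth}\label{th:apriori}
For every $f\in K(z)$ of degree $d>1$, there is $C\ge 1$ such that
\begin{gather}
 \Lambda(f)^n\le\Lip(f^n)\le C\cdot\Lambda(f)^n
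 \quad\text{for every }n\in\bN.\label{eq:apriori}
\end{gather}
In particular, if $f$ has no repelling cycle, then its iterates are uniformly
Lipschitz on $\bP^1$, and $J(f)=\emptyset$.
\end{mainth}

Over $\bC$, the equality of the corresponding exponential growth rates is due to
Przytycki (see \cite{BE14}). An equality of rates would not give the last
assertion, which needs the bounded factor in \eqref{eq:apriori}.

The proofs of Theorems \ref{th:attracting} and \ref{th:apriori} rest on two principles.
We use the first as Okuyama \cite{Okuyama18}, following Buff--Gauthier \cite{BG15}, did to bound
the proximity of $f^n$ to a moving target; the second has a loose analogue there. A potential
whose Laplacian is bounded below by a multiple of $-\mu_f$ obeys the maximum
principle on a Fatou component; and a bounded total mass must be shared among the
disjoint preimages of a set. We apply both principles to $\log(f^n)^\#$. The first leads to Theorem \ref{th:attracting}; a complex
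model for this step is Przytycki's study \cite{Przytycki85} of the exponent of
harmonic measure on the boundary of a basin. The second gives Lemma
\ref{th:mass}, a quantitative relative of Lappan's five-point theorem
\cite{Lappan74}, and leads to Theorem \ref{th:apriori}.

\subsection{Repelling density in any characteristic}

Let $R(f)$ be the set of repelling periodic points of $f$ in $\bP^1$.
Hsia \cite{Hsia00} proved that $J(f)$ lies in the closure of the set of all
periodic points, and conjectured \cite[Conjecture 4.3]{Hsia00} that
\begin{gather}
 \overline{R(f)}=J(f)\quad\text{in }\bP^1.\label{eq:density}
\end{gather}
B\'ezivin \cite{Bezivin01} proved \eqref{eq:density} over $\bC_p$ when
$R(f)\neq\emptyset$, and later work has concentrated on finding one repelling
cycle when $J(f)\neq\emptyset$. This was done by Okuyama \cite{Okuyama12} when
$\chr K=0$ and $\mu_f$ has positive Lyapunov exponent, by Luo \cite{Luo22} in
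residue characteristic $0$, and by Favre--Rivera-Letelier \cite{FR25} for tame
functions. Degrees two and three were treated by Doyle--Jacobs--Rumely
\cite{DJR16} and Truong \cite{Truong26}, and functions with coefficients algebraic
over $\mathbb{Q}_p$ by Fan--Nie--Wang \cite{FNW26}.

Theorem \ref{th:apriori} provides this repelling cycle in all cases. When
$\chr K>0$, however, one repelling cycle does not imply density. The complete
answer is as follows.

\begin{mainth}\label{th:repelling}
Let $d>1$. A function $f\in K(z)$ of degree $d$ satisfies \eqref{eq:density}
if and only if $\#R(f)\notin\{1,2\}$. All $f\in K(z)$ of degree $d$ satisfy
\eqref{eq:density} if and only if $d(d-1)\neq 0$ in $K$.
\end{mainth}

The examples showing the necessity of the last condition are elementary, and we
claim no priority for them.

\subsection{Organization of the article}
Section \ref{sec:background} collects what we use about $\sP^1$, the chordal
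derivative, and potential theory. Section \ref{sec:key} contains a closing lemma
on the boundary of a basin and the mass estimate for chordal derivatives.
Theorems \ref{th:attracting}, \ref{th:apriori}, and \ref{th:repelling} are proved
in Sections \ref{sec:attracting}, \ref{sec:apriori}, and \ref{sec:repelling}.

\section{Background}\label{sec:background}

General references are \cite{BR10,Benedetto19,FR10}. Let $\cO_K$ be the valuation
ring of $K$. The residue field is algebraically closed, so infinite, and $|K^*|$
is dense in $\bR_{>0}$.

\subsection{The Berkovich projective line}

A point $\cS$ of $\sA^1=\sP^1\setminus\{\infty\}$ is a multiplicative seminorm
$\phi\mapsto|\phi|(\cS)$ on $K[z]$ extending $|\cdot|$. It is the limit of the
supremum norms on a nested sequence of closed disks in $K$, and the limit
$\diam\cS$ of their radii is positive unless $\cS\in K$. The Gauss point
$\cS_{\can}$ corresponds to $\cO_K$, and its images under $\PGL(2,K)$ are the
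points of type II.

The space $\sP^1$ is a compact, Hausdorff, and locally connected tree, in which
$\bP^1$ is dense. A non-constant $h\in K(z)$ acts on it as a continuous open map
with finite fibers, preserving the types of points. Hence for a domain $\Omega$
and a component $\Omega'$ of $h^{-1}(\Omega)$, the map $h:\Omega'\to\Omega$ is
open, closed, and surjective.

Write $\cS'\le\cS$ if $|\phi|(\cS')\le|\phi|(\cS)$ for all $\phi\in K[z]$, and put
\begin{gather*}
 \sD(\cS):=\{\cS'\in\sA^1:\cS'\le\cS\}.
\end{gather*}
This set is compact and connected, and $\sD(\cS)\setminus\{\cS\}$ is open.
The points $\ge\cS$ form, with $\infty$, the totally ordered arc $[\cS,\infty]$,
which lies in every domain containing both its ends. A decreasing sequence in
$\sA^1$ converges to its infimum.

\begin{lemma}\label{th:tree}
Let $\Omega$ be a domain in $\sP^1$ containing $\infty$. If $\cS\notin\Omega$,
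then $\sD(\cS)\cap\overline{\Omega}\subset\{\cS\}$. Moreover,
$\sP^1\setminus\Omega$ is the disjoint union of the sets $\sD(\cS)$,
$\cS\in\partial\Omega$.
\end{lemma}

\begin{proof}
If $\cS'\in\sD(\cS)\cap\Omega$, then $\cS\in[\cS',\infty]\subset\Omega$.
So for $\cS\notin\Omega$, the open set $\sD(\cS)\setminus\{\cS\}$ misses $\Omega$,
and hence $\overline{\Omega}$. For each $\cS'\notin\Omega$, the arc $[\cS',\infty]$
meets $\partial\Omega$, and does so only once by the first assertion.
\end{proof}

\subsection{The chordal derivative}

The chordal metric is given on $K$ by
$[z,w]=|z-w|/(\max\{1,|z|\}\max\{1,|w|\})$. It is a complete ultrametric of
diameter $1$ on $\bP^1$, and induces the same topology as $\sP^1$ does. The group
$\PGL(2,\cO_K)$ acts transitively by isometries. Put
$B(z,r):=\{w\in\bP^1:[z,w]\le r\}$. For a non-zero $\phi\in K[z]$ of degree
$\le\ell$, factorization gives
\begin{gather}
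 \frac{|\phi(z)|}{\max\{1,|z|\}^\ell}=c\prod_{s=1}^\ell[z,w_s],\label{eq:factor}
\end{gather}
where $c>0$ and the $w_s$ are the zeros of $\phi$ and $\ell-\deg\phi$ copies
of $\infty$.

Let $h=P/Q$ be of degree $D>0$, with coprime $P,Q\in K[z]$. Put $W_h:=P'Q-PQ'$ and
$T_h:=\log\max\{|P|,|Q|\}-D\log^+|z|$; the latter is a continuous real function
on $\sP^1$. We have
\begin{gather}
 h^\#=|h'|\frac{\max\{1,|z|\}^2}{\max\{1,|h|\}^2}
 =\frac{|W_h|}{\max\{1,|z|\}^{2D-2}}\,e^{-2T_h}.\label{eq:sharp}
\end{gather}
So $h^\#$ extends to a continuous function $\sP^1\to\bR_{\ge 0}$, and the chain
rule holds on $\sP^1$.

The function $h$ is \emph{separable} if $W_h\neq 0$. Then its critical divisor
$\Crit(h)$ consists of the $2D-2$ points given by \eqref{eq:factor} for $W_h$.
The multiplicity of $x$ in $\Crit(h)$ is $\deg_xh-1$ if $\deg_xh\neq 0$ in $K$,
and is at least $\deg_xh$ otherwise. If $h$ is inseparable, then $D>1$ and all
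fixed points of all $h^n$ have multiplier $0$. They are then simple, so $h$ has
infinitely many cycles. This remark applies over the residue field as well.

\begin{lemma}\label{th:taylor}
For every non-constant $h\in K(z)$, there is $L=L(h)>\Lip(h)\ge 1$ such that the
following hold for every $z\in\bP^1$.
\begin{enumerate}
\item[(i)] $[h(z),h(w)]\le\max\{h^\#(z)[z,w],L[z,w]^2\}$ for every $w\in\bP^1$.
\item[(ii)] If $0<r<h^\#(z)/L$, then $h$ maps $B(z,r)$ onto $B(h(z),h^\#(z)r)$ and
multiplies all distances there by $h^\#(z)$. In particular, $h^\#$ is constant on
$B(z,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Lip(h)<\infty$ \cite[Theorem 2.14]{Silverman07}, and $\Lip(h)\ge 1$ since
$h$ is surjective. Fix $\rho\in|K^*|$ with $\rho\Lip(h)<1$, and put $L:=\rho^{-2}$.
Composing $h$ with isometries, assume $z=h(z)=0$. Then $|h|<1$ on $B(0,\rho)$, so
$h(w)=\sum_{j\ge 1}a_jw^j$ there, with $|a_j|\le\rho^{-j}$ and $|a_1|=h^\#(0)$.
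Hence for $w,w'\in B(0,\rho)$,
\begin{gather*}
 |h(w)-h(w')-a_1(w-w')|\le L\max\{|w|,|w'|\}|w-w'|.
\end{gather*}
This gives (i) if $[z,w]\le\rho$, and otherwise (i) is trivial. In (ii) we have
$r<\rho$, and the same inequality gives the assertion on distances. It also shows
that for $|y|\le|a_1|r$, the map $w\mapsto w-(h(w)-y)/a_1$ is a contraction of
$B(0,r)$. Its fixed point solves $h(w)=y$.
\end{proof}

The inverse of the map in (ii) is again a convergent power series in the above
coordinates. The next lemma is a weak form of an inequality used in \cite{FR25}.

\begin{lemma}\label{th:cauchy}
For every $\cS\in\sP^1\setminus\bP^1$, the numbers $h^\#(\cS)$ are bounded
independently of the non-constant $h\in K(z)$.
\end{lemma}

\begin{proof}
Cauchy's estimate on disks gives $|\phi'|(\cS)\le|\phi|(\cS)/\diam\cS$ for
$\phi\in K[z]$. So $|W_h|\le\max\{|P|,|Q|\}^2/\diam\cS$ at $\cS$, and
$h^\#(\cS)\le\max\{1,|z|(\cS)\}^2/\diam\cS$.
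\end{proof}

\subsection{Potential theory and dynamics on $\sP^1$}

We normalize the Laplacian so that $\Delta\log|h|=h^*\delta_0-h^*\delta_\infty$.
Let $f\in K(z)$ be of degree $d>1$. The dynamical Green function
$g_f:=\sum_{j\ge 0}d^{-j-1}T_f\circ f^j$ is continuous on $\sP^1$, and
\begin{gather*}
 d\cdot g_f=T_f+g_f\circ f,\quad
 \Delta(g_f+\log^+|z|)=\mu_f-\delta_\infty,\quad f^*\mu_f=d\cdot\mu_f
\end{gather*}
(see \cite[\S10]{BR10}). For a separable $f$ and $m\in\bN$, put
\begin{gather*}
 \varphi_m:=\log(f^m)^\#+2g_f-2g_f\circ f^m=\sum_{j=0}^{m-1}\varphi_1\circ f^j.
\end{gather*}
This function is bounded from above. From \eqref{eq:sharp} we obtain,
as in \cite[\S5]{Okuyama12},
\begin{gather}
 \varphi_1=\log|W_f|-(2d-2)(g_f+\log^+|z|),\label{eq:phione}\\
 \Delta\varphi_m=\Crit(f^m)-(2d^m-2)\mu_f.\label{eq:laplacian}
\end{gather}

We use the following standard facts.
\begin{enumerate}
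\item[(F1)] A superharmonic function on a domain $\Omega\neq\sP^1$ which extends
continuously to $\overline{\Omega}\to\bR\cup\{+\infty\}$ attains its minimum on
$\partial\Omega$ \cite[Proposition 8.14]{BR10}.
\item[(F2)] The set $J(f)$ is closed in $\bP^1$ and totally invariant, and the
periodic points in it are exactly those of $R(f)$. The backward orbit of each
point of $J(f)$ is infinite and dense in $J(f)$ \cite[Chapter 5]{Benedetto19}.
\item[(F3)] The components of an immediate basin are components of
$\sP^1\setminus\sJ(f)$ \cite[Chapter 9]{Benedetto19}. Every periodic point in
$\sJ(f)\setminus\bP^1$ is of type II \cite[Theorem 8.7]{Benedetto19}.
\end{enumerate}

\section{Key lemmas}\label{sec:key}

\subsection{Periodic points on the boundary of a basin}\label{sec:basin}

Let $f\in K(z)$ be of degree $d>1$ and fix $\infty$ with multiplier $\lambda$,
where $0<|\lambda|<1$. Put $U_0:=\sP^1\setminus\sD(\cS_{\can})$, so that
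$\partial U_0=\{\cS_{\can}\}$. After a conjugation by a dilation, we can assume that
\begin{gather}
 |f|=|z|/|\lambda|\quad\text{and}\quad f^\#=|\lambda|
 \quad\text{on }\overline{U_0}.\label{eq:normal}
\end{gather}
Let $U$ be the immediate basin of $\infty$, and $U_n$ the component of
$f^{-n}(U_0)$ containing $\infty$. Then $\overline{U_n}\subset U_{n+1}$, and
$\partial U_n$ is a subset of the finite set $f^{-n}(\cS_{\can})$. Since every arc
in $U$ is compact, $U=\bigcup_nU_n$. Moreover, $U_{n+1}$ is a component of
$f^{-1}(U_n)$ and $U$ is a component of $f^{-1}(U)$.

\begin{lemma}\label{th:closing}
Let $\gamma:\sP^1\to\bR$ be continuous and $\epsilon>0$. Then there is $N\in\bN$
such that for every $n\ge N$ and every $\cS\in\partial U_n$, some fixed point
$\cS^*\in\partial U$ of $f^{n+1}$ satisfies
\begin{gather*}
 f^j(\cS^*)\le f^j(\cS)\le\cS_{\can}\quad\text{and}\quad
 |\gamma(f^j(\cS^*))-\gamma(f^j(\cS))|\le\epsilon
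\end{gather*}
for every $j\in\{0,\ldots,n-N\}$.
\end{lemma}

\begin{proof}
For $\cS\in\partial U_n$, call $X(\cS):=\sD(\cS)\cap U$ a \emph{piece} of level $n$.
It is connected, since it contains the arc from any of its points to $\cS$.
By Lemma \ref{th:tree}, the finitely many pieces of level $n$ are the components
of $U\setminus U_n$. Each piece of level $n+1$ lies in one of level $n$.

Only finitely many pieces carry an oscillation of $\gamma$ greater than
$\epsilon$. Otherwise, K\"onig's lemma gives a nested sequence of such pieces
$X(\cT_n)$, $\cT_n\in\partial U_n$. The decreasing sequence $(\cT_n)$ tends to some
$\cT\notin U$, and Lemma \ref{th:tree} gives
$\bigcap_n\overline{X(\cT_n)}\subset\sD(\cT)\cap\overline{U}\subset\{\cT\}$.
By compactness, this contradicts the continuity of $\gamma$ at $\cT$.

Choose $N$ so that $\gamma$ oscillates by at most $\epsilon$ on every piece of
level $\ge N$, and that $f^{-1}(\infty)\cap U\subset U_N$. Every component of
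$f^{-1}(U_n)$ contains a preimage of $\infty$, and lies in $U$ if it meets $U$.
So for $n\ge N$, using also the openness of $f$, we have
\begin{gather}
 f^{-1}(U_n)\cap U=U_{n+1}\quad\text{and}\quad
 f^{-1}(\partial U_n)\cap U=\partial U_{n+1}.\label{eq:full}
\end{gather}
Then $f:U\setminus U_{n+1}\to U\setminus U_n$ is open and closed, so
\begin{gather}
 f(X(\cT))=X(f(\cT))\quad\text{for }\cT\in\partial U_{n+1},\ n\ge N.\label{eq:markov}
\end{gather}

Now fix $n\ge N$ and $\cS\in\partial U_n$, and put $h:=f^{n+1}$. We claim that
\begin{gather}
 h(X(\cS))\supset U\setminus U_0.\label{eq:cover}
\end{gather}
First, $h$ has a zero in $\sD(\cS)$. If not, then $1/h$ has no pole in $\sD(\cS')$
for some $\cS'>\cS$ near the type II point $\cS$, and the maximum principle on
this disk gives $|h|(\cS')\le|h|(\cS)=1/|\lambda|$. But $\cS'\in U_n$ by Lemma
\ref{th:tree}, so $|h|(\cS')>1/|\lambda|$ by \eqref{eq:normal}, a contradiction.

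This zero lies outside $U_{n+1}$, while $\cS\in U_{n+1}$. So $X(\cS)$ meets
$\partial U_{n+1}$, and $\cS_{\can}\in h(X(\cS))$. The non-empty set
$h(X(\cS))\setminus U_0$ is closed in $U\setminus U_0$. It is also open there,
because $X(\cS)\setminus\{\cS\}$ is open and $h(\cS)\in U_0$. Since
$U\setminus U_0=X(\cS_{\can})$ is connected, \eqref{eq:cover} follows.

Put $\cS_0:=\cS$. By \eqref{eq:cover}, there is $\cS_1\in X(\cS_0)$ with
$h(\cS_1)=\cS_0$. Suppose that $\cS_i\in X(\cS_{i-1})$ with $h(\cS_i)=\cS_{i-1}$ has
been chosen. Then $\cS_i\in\partial U_{n+i(n+1)}$ by \eqref{eq:full}, and
$h(X(\cS_i))=X(\cS_{i-1})\ni\cS_i$ by \eqref{eq:markov}. So there is
$\cS_{i+1}\in X(\cS_i)$ with $h(\cS_{i+1})=\cS_i$.

The decreasing sequence $(\cS_i)$ converges to a fixed point $\cS^*$ of $h$ in
$\overline{X(\cS)}\cap\partial U$. For $0\le j\le n-N$, \eqref{eq:markov} puts
$f^j(\cS^*)$ in the closure of the piece $X(f^j(\cS))$ of level $n-j\ge N$.
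This gives both assertions.
\end{proof}

\subsection{The chordal derivative over small balls}

The logarithm of the maximum of $h^\#$ on the fiber $h^{-1}(y)$ behaves like a
potential in $y$ of total mass $2$, whatever the degree of $h$. Among $q$ disjoint
balls, one then has mass at most $2/q$. We give a purely algebraic proof of the
resulting estimate.

\begin{lemma}\label{th:mass}
Let $h\in K(z)$ be non-constant and separable, and $0<r<\delta\le 1$. Let
$y_1,\ldots,y_q\in\bP^1$ have mutual distances $\ge\delta$. Then
\begin{gather*}
 \sup_{h^{-1}(\bigcup_iB(y_i,r))}h^\#\ge\delta^2r^{2/q}\sup_{\bP^1}h^\#.
\end{gather*}
\end{lemma}

\begin{proof}
Approximating $r$ from below, assume $r\in|K^*|$. Replacing $h(z)$ by $h(1/z)$ if
necessary, assume $\sup_{\bP^1}h^\#=\sup_{\cO_K}h^\#$. Let $D:=\deg h$, and consider
the characteristic polynomial of $h'\in K(z)$ over the subfield $K(h)$. It gives
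$a_1,\ldots,a_D\in K(y)$ and a finite set $Z\supset\{\infty,h(\infty)\}$ such that
\begin{gather}
 \prod_{x\in h^{-1}(y)}(t-h'(x))=t^D+a_1(y)t^{D-1}+\cdots+a_D(y)
 \quad\text{for }y\in\bP^1\setminus Z.\label{eq:charpoly}
\end{gather}
By \eqref{eq:sharp}, $|h'(x)|\le h^\#(x)\max\{1,|y|\}^2$ for $x\in h^{-1}(y)$,
with equality if $x\in\cO_K$. So
\begin{gather}
 u_j(y):=\frac{|a_j(y)|}{\max\{1,|y|\}^{2j}}\le\Bigl(\max_{h^{-1}(y)}h^\#\Bigr)^j
 \quad\text{for }y\in\bP^1\setminus Z.\label{eq:coefficient}
\end{gather}
In particular $u_j$ is bounded, so $a_j$ is a polynomial of degree $\le 2j$.

Fix $x_0\in\cO_K\setminus h^{-1}(Z)$ with $h'(x_0)\neq 0$. Since $h'(x_0)$ is a root
of \eqref{eq:charpoly} for $y=h(x_0)$, some $j$ satisfies
$|a_j(h(x_0))|\ge|h'(x_0)|^j$, that is, $u_j(h(x_0))\ge h^\#(x_0)^j$.
By \eqref{eq:factor} and $[\cdot,\cdot]\le 1$, we can write
\begin{gather*}
 u_j(y)=c\prod_{s=1}^{2j}[y,w_s],\quad\text{where }c\ge h^\#(x_0)^j.
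\end{gather*}
The $q$ balls $\{[\cdot,y_i]<\delta\}$ are disjoint, so for some $i$ the $i$-th
contains at most $2j/q$ of the $w_s$. Since the residue field is infinite, there is
$y\in B(y_i,r)\setminus Z$ with $[y,w_s]\ge r$ for every $s$. If
$[y_i,w_s]\ge\delta$, then also $[y,w_s]\ge\delta$. Hence
$u_j(y)\ge c\,\delta^{2j}r^{2j/q}$, and \eqref{eq:coefficient} gives
\begin{gather*}
 \max_{h^{-1}(y)}h^\#\ge\delta^2r^{2/q}h^\#(x_0).
\end{gather*}
Only finitely many $x_0\in\cO_K$ were excluded, so the lemma follows.
\end{proof}

Taking for the $y_i$ the preimages of one point, we get a locally uniform bound.

\begin{lemma}\label{th:local}
Let $f\in K(z)$ be separable and of degree $d>1$, and let $V$ be the finite set of
critical values of $f^3$. For every $\eta\in(0,1)$, there is $c>0$ such that
\begin{gather*}
 \sup_{f^{-n}(B(y,r))}(f^n)^\#\ge c\,r^{1/4}\sup_{\bP^1}(f^n)^\#
\end{gather*}
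for all $n\ge 3$, all $r\in(0,1)$, and all $y\in\bP^1$ at distance $\ge\eta$
from $V$.
\end{lemma}

\begin{proof}
Let $L:=L(f^3)$. Each point of $f^{-3}(y)$ is at distance $\ge\eta/L$ from the
critical points of $f^3$. So $f^{-3}(y)$ consists of $q:=d^3\ge 8$ points $y_i$. By
\eqref{eq:factor} and \eqref{eq:sharp}, $(f^3)^\#(y_i)\ge\kappa$ for some
$\kappa\in(0,1)$ depending only on $f$ and $\eta$.

Put $\delta:=\kappa/(2L)$. By Lemma \ref{th:taylor}(ii), $f^3$ is injective and
$(f^3)^\#\ge\kappa$ on each $B(y_i,\delta)$. Thus the $y_i$ have mutual distances
$>\delta$. Also $f^3(B(y_i,\delta r))\subset B(y,r)$. Lemma \ref{th:mass} for
$h=f^{n-3}$ and the chain rule give
\begin{gather*}
 \sup_{f^{-n}(B(y,r))}(f^n)^\#
 \ge\kappa\delta^2(\delta r)^{2/q}\sup_{\bP^1}(f^{n-3})^\#
 \ge\frac{\kappa\delta^3}{L}\,r^{1/4}\sup_{\bP^1}(f^n)^\#.\qedhere
\end{gather*}
\end{proof}

\section{Proof of Theorem \ref{th:attracting}}\label{sec:attracting}

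Let $f$ and its attracting cycle be as in the first part of Theorem
\ref{th:attracting}. Then $f$ is separable. Local degrees are multiplicative, so
the hypothesis passes to iterates of $f$. Hence we can assume that we are in the
setting of Subsection \ref{sec:basin}.

The only periodic point in $U$ is $\infty$, which is not critical. So an orbit in
$U$ meets each critical point at most once. Hence there is $e\ge 2$ such that
\begin{gather}
 \deg_xf^n\le e\quad\text{for all }x\in U\cap\bP^1\text{ and }n\in\bN,\label{eq:degree}
\end{gather}
and by the hypothesis these local degrees are non-zero in $K$. Let $N$ be given by
Lemma \ref{th:closing} for
\begin{gather*}
 \gamma:=(2d-2)g_f\quad\text{and}\quad\epsilon:=-\frac{\log|\lambda|}{2e}>0.
\end{gather*}

For $n>N$, put $m:=n-N$ and consider the function
\begin{gather*}
 v:=\varphi_m+\Bigl(1-\frac{1}{e}\Bigr)\log|f^n|.
\end{gather*}
We have $\mu_f(U)=0$, and $f^n$ has no zero in $U_n$. So \eqref{eq:laplacian} gives
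\begin{gather*}
 \Delta v=\Crit(f^m)-\Bigl(1-\frac{1}{e}\Bigr)(f^n)^*\delta_\infty\quad\text{on }U_n.
\end{gather*}
Let $x\in U_n$ be a critical point of $f^m$. Then $f^n(x)\in U_0$ is preperiodic,
so it equals $\infty$ by \eqref{eq:normal}. By \eqref{eq:degree}, the multiplicity
of $x$ in $\Crit(f^m)$ is
\begin{gather*}
 \deg_xf^m-1\le\deg_xf^n-1\le\Bigl(1-\frac{1}{e}\Bigr)\deg_xf^n.
\end{gather*}
Hence $\Delta v\le 0$ on $U_n$. Extended by continuity to the finitely many poles
of $f^n$, the function $v$ is thus continuous as a map
$\overline{U_n}\to\bR\cup\{+\infty\}$ and superharmonic on $U_n$.

On $\partial U_n$ we have $|f^n|=1$, so $v=\varphi_m$ there. By (F1) and
\eqref{eq:normal}, some $\cS\in\partial U_n$ satisfies
\begin{gather}
 \varphi_m(\cS)\le v(\cS_{\can})
 \le\Bigl(\frac{n}{e}-N\Bigr)\log|\lambda|+4\sup_{\sP^1}|g_f|.\label{eq:small}
\end{gather}
Let $\cS^*\in\partial U$ be the fixed point of $f^{n+1}$ which Lemma
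\ref{th:closing} associates to $\cS$. On $\sD(\cS_{\can})$, \eqref{eq:phione} reads
$\varphi_1=\log|W_f|-\gamma$, and $|W_f|$ is monotone for the order $\le$.
Therefore $\varphi_1(f^j(\cS^*))\le\varphi_1(f^j(\cS))+\epsilon$ for $0\le j<m$.
With \eqref{eq:small}, this yields
\begin{multline*}
 \log(f^{n+1})^\#(\cS^*)=\varphi_{n+1}(\cS^*)\\
 \le\varphi_m(\cS)+m\epsilon+(N+1)\sup_{\sP^1}\varphi_1
 \le\frac{n}{2e}\log|\lambda|+O(1)
\end{multline*}
as $n\to\infty$. Fix $n$ so large that $h:=f^{n+1}$ satisfies $h^\#(\cS^*)<1$.

By (F3), $\cS^*\in\partial U\subset\sJ(f)$. So $\cS^*$ is not classical by (F2), and
is of type II by (F3). By the chain rule, the value of $h^\#$ at a fixed point is
invariant under conjugation. We can thus change the coordinate so that
$\cS^*=\cS_{\can}$. Then $h=P/Q$, where $P,Q\in\cO_K[z]$ have non-zero reductions and
$\tilde{h}=\tilde{P}/\tilde{Q}$ is non-constant. Since
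$|W_h|(\cS_{\can})=h^\#(\cS_{\can})<1$, we have $\tilde{h}'=0$. So $\cS^*$ is an
inseparable periodic point.

We now follow \cite[Lemme 4.1]{RL05}. The inseparable function $\tilde{h}$ has
infinitely many cycles, and all but finitely many avoid $\infty$ and the zeros of
$\tilde{Q}$. Let $\zeta$ be a point of such a cycle, of period $\ell$. Then
$h^\ell=P_\ell/Q_\ell$ with $P_\ell,Q_\ell\in\cO_K[z]$ and $\tilde{Q}_\ell(\zeta)\neq 0$,
and $\zeta$ is a simple zero of $\tilde{P}_\ell-z\tilde{Q}_\ell$. By Hensel's lemma,
$\zeta$ lifts to a fixed point of $h^\ell$. Its multiplier reduces to
$(\tilde{h}^\ell)'(\zeta)=0$. Hence $f$ has infinitely many attracting cycles.

Finally, let $f$ be any function of degree $d>1$ with finitely many attracting
cycles. Then $f$ is separable, and has at most $2d-2$ critical points. A cycle of
multiplier $0$ contains one of them. Any other attracting cycle has one in its
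immediate basin, by what we have just shown. Distinct cycles have disjoint basins,
so there are at most $2d-2$ of them. \qed

\section{Proof of Theorem \ref{th:apriori}}\label{sec:apriori}

Put $\Lambda:=\Lambda(f)$ and $L:=L(f)$. If $f^m(z)=z$, then
$(f^m)^\#(z)^n=(f^{mn})^\#(z)\le\Lip(f^n)^m$. With $\Lip(f^n)\ge 1$, this gives the
lower bound in \eqref{eq:apriori}, and in particular $\Lambda<\infty$.

For $n\ge 0$, put
\begin{gather*}
 D_n:=\Lambda^{-n}(f^n)^\#\quad\text{and}\quad A_n:=\sup_{\bP^1}D_n.
\end{gather*}
Then $D_{m+n}=D_m\cdot(D_n\circ f^m)$, and by the definition of $\Lambda$,
\begin{gather}
 D_m(z)\le 1\quad\text{whenever }z\in\bP^1\text{ and }f^m(z)=z.\label{eq:periodic}
\end{gather}
The main point is that $(A_n)$ is bounded. Assume that it is not. Then $f$ is
separable. Let $V$ be as in Lemma \ref{th:local}, and $\nu:=\#V$.

\subsection*{Orbits near $V$}
For $b\in V$, put $\beta(b):=f^\#(b)$ if this is non-zero, and $\beta(b):=L^{-\nu}$
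otherwise. By Lemma \ref{th:taylor}(ii) and the continuity of $f^\#$, we can fix
$\eta\in(0,1)$ such that $f^\#\le\beta(b)$ on $B(b,\eta)$ for every $b\in V$, and
that distinct points of $V\cup f(V)$ are more than $L\eta$ apart. Let
$Y\neq\emptyset$ be the set of points of $\bP^1$ at distance $\ge\eta$ from $V$.
We claim that for $x\in\bP^1$ and $j\ge 0$,
\begin{gather}
 D_j(x)\le L^\nu\quad\text{if }f^i(x)\notin Y\text{ for all }0\le i<j.\label{eq:near}
\end{gather}
Indeed, pick $b_i\in V$ with $[f^i(x),b_i]<\eta$. For $i<j-1$ we have
$[f(b_i),b_{i+1}]\le L\eta$, so $f(b_i)=b_{i+1}$. Hence $b_0,\ldots,b_{j-1}$ consists
of some complete turns around a cycle in $V$, possibly none, and at most $\nu$
other terms. Over a complete turn, the product of the $\beta(b_i)/\Lambda$ is at
most $1$. This follows from \eqref{eq:periodic} if the cycle contains no critical
point, and from the choice of $L^{-\nu}$ if it does. Each remaining factor is at
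most $L$, so \eqref{eq:near} holds.

Let $c$ be given by Lemma \ref{th:local} for this $\eta$. Since $(A_n)$ is unbounded,
we can fix $n\ge 3$ such that $A:=A_n$ equals $\max_{0\le j\le n}A_j$ and is so large
that
\begin{gather}
 r:=\frac{1}{2LA^3}<\eta\quad\text{and}\quad
 c\,r^{1/4}A=c\Bigl(\frac{A}{2L}\Bigr)^{1/4}>2L^\nu.\label{eq:choice}
\end{gather}
By the strong triangle inequality, $B(y,r)\subset Y$ for every $y\in Y$.

\subsection*{Inverse branches}
Suppose that $1\le m\le n$ and that $x\in\bP^1$ satisfies $D_m(x)\ge 2$. We claim
that there is an inverse branch
\begin{gather}
 \psi:B(f^m(x),r)\to B(x,r)\label{eq:branch}
\end{gather}
of $f^m$ which divides all distances by $(f^m)^\#(x)\ge 2$, and on whose image
$D_m\equiv D_m(x)$.

Put $x_j:=f^j(x)$ and $r_j:=r/(f^{m-j})^\#(x_j)$. For $0\le j<m$, we have
\begin{gather*}
 1\le D_m(x)\le A\cdot D_{m-j}(x_j)\le A^2D_1(x_j).
\end{gather*}
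Since $\Lambda\ge 1$, it follows that $r_j\le Ar<A^{-2}/L\le f^\#(x_j)/L$. By Lemma
\ref{th:taylor}(ii), $f$ maps $B(x_j,r_j)$ onto $B(x_{j+1},r_{j+1})$ and multiplies
distances by $f^\#(x_j)$. The inverse of the composition of these maps is the
required $\psi$.

\subsection*{An expanding backward orbit}
Let $y\in Y$. By Lemma \ref{th:local} and \eqref{eq:choice}, there is $x\in\bP^1$ with
$f^n(x)\in B(y,r)\subset Y$ and $D_n(x)>2L^\nu$. Let $j\ge 0$ be minimal with
$x':=f^j(x)\in Y$, and put $m:=n-j$. By \eqref{eq:near}, $D_m(x')>2$, and so $m\ge 1$.
The branch \eqref{eq:branch} for $x'$ is defined at $y$. It sends $y$ to a point
$y'\in B(x',r)\subset Y$ with $f^m(y')=y$ and $D_m(y')\ge 2$.

Repeating this, we get points $y_0,y_1,\ldots$ in $Y$ and integers
$m_i\in\{1,\ldots,n\}$ such that
\begin{gather*}
 f^{m_i}(y_i)=y_{i-1}\quad\text{and}\quad D_{m_i}(y_i)\ge 2
 \quad\text{for every }i\ge 1.
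\end{gather*}
Let $\psi_i:B(y_{i-1},r)\to B(y_i,r)$ be the corresponding branch \eqref{eq:branch}.

\subsection*{Closing the orbit}
The sequence $(y_i)$ has a cluster point $\cS$ in the compact space $\sP^1$.
For each $s\in\bN$, the closed set
\begin{gather*}
 \Bigl\{\cS'\in\sP^1:\max_{1\le t\le sn}(f^t)^\#(\cS')\ge 2^s\Bigr\}
\end{gather*}
contains $y_i$ for all $i\ge s$, so it contains $\cS$. By Lemma \ref{th:cauchy},
$\cS$ must be a classical point. Hence there are $i<i'$ with
$y_i,y_{i'}\in B(\cS,r)$, so that $B(y_i,r)=B(y_{i'},r)$.

Now $\psi_{i'}\circ\cdots\circ\psi_{i+1}$ is a contraction of this complete ball, and
has a fixed point $z$. For $t:=m_{i+1}+\cdots+m_{i'}$, we have $f^t(z)=z$ and
$D_t(z)\ge 2^{i'-i}$. This contradicts \eqref{eq:periodic}. Therefore
$M:=\sup_{n\ge 0}A_n$ is finite.

\subsection*{From derivatives to distances}
Let now $n\in\bN$ and $z,w\in\bP^1$ be arbitrary, and put $\rho_j:=[f^j(z),f^j(w)]$.
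Iterating Lemma \ref{th:taylor}(i) along the orbit of $z$, and using the chain rule
and $(f^j)^\#\le M\Lambda^j$, we have
\begin{gather}
 \rho_m\le\max\Bigl\{M\Lambda^m\rho_0,\
 \max_{0\le j<m}M\Lambda^{m-j-1}L\rho_j^2\Bigr\}
 \quad\text{for every }m\in\bN.\label{eq:recursion}
\end{gather}
Suppose that $LM^2\Lambda^n\rho_0\le 1$. Then $\rho_m\le M\Lambda^m\rho_0$ for all
$m\le n$, by induction. Indeed, this bound for $j<m$ gives $ML\rho_j\le 1$, so the
$j$-th inner term in \eqref{eq:recursion} is at most
$\Lambda^{m-j-1}\rho_j\le M\Lambda^m\rho_0$. If instead $LM^2\Lambda^n\rho_0>1$, then
trivially $\rho_n\le LM^2\Lambda^n\rho_0$. Since $L,M\ge 1$, \eqref{eq:apriori} holds
with $C=LM^2$.

If $f$ has no repelling cycle, then $\Lambda=1$, which gives the last
assertion. \qed

\section{Proof of Theorem \ref{th:repelling}}\label{sec:repelling}

Let $f\in K(z)$ be of degree $d>1$. If $R(f)=\emptyset$, then \eqref{eq:density}
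holds by Theorem \ref{th:apriori}. Assume that $R(f)\neq\emptyset$. Then $f$ is
separable and $J(f)$ is infinite. Put
\begin{gather*}
 \Sigma:=\{x\in\bP^1:f^n(x)\in R(f)\text{ and }\deg_xf^n\neq 0\text{ in }K,
 \text{ for some }n\ge 0\}.
\end{gather*}
Then $R(f)\subset\Sigma\subset J(f)$ and $f(\Sigma)\subset\Sigma$. A point
$x\in f^{-1}(\Sigma)$ belongs to $\Sigma$ if and only if $\deg_xf\neq 0$ in $K$.

\subsection*{The case where $\Sigma$ is finite}
Counting the multiplicities of $\Crit(f)$ on $f^{-1}(\Sigma)$, we get
\begin{gather*}
 2d-2\ge\sum_{x\in f^{-1}(\Sigma)}\deg_xf-\#\Sigma=(d-1)\cdot\#\Sigma.
\end{gather*}
So $1\le\#R(f)\le\#\Sigma\le 2$, and \eqref{eq:density} fails.

If $\Sigma=R(f)$, then each point of $\Sigma$ has exactly one preimage in $\Sigma$,
and this preimage is simple. Summing the local degrees over a fiber gives $d=1$
in $K$. Otherwise $R(f)=\{b\}$ and $\Sigma=\{b,b'\}$, where $f(b')=f(b)=b$. Then $b'$
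has no preimage in $\Sigma$, and so $d=0$ in $K$. In both cases $d(d-1)=0$ in $K$.

\subsection*{The case where $\Sigma$ is infinite}
We prove \eqref{eq:density} by the classical homoclinic argument
(cf.\ \cite{Bezivin01}); then $R(f)$ is infinite.

Every point of $\Sigma$ is preperiodic, so only finitely many of them lie on the
orbits of critical points. Pick $x\in\Sigma$ on none of these orbits. Then no
iterated preimage of $x$ is critical, and all of them lie in $\Sigma$. Replacing $x$
by one of them, assume that $x$ is not periodic. By (F2), it suffices to
approximate each iterated preimage $w$ of $x$ by points of $R(f)$.

Choose $s\in\bN$ such that $b:=f^s(w)\in R(f)$ and that $e:=\deg_wf^s$ is non-zero
in $K$. Let $m$ be the period of $b$, and $\sigma:=(f^m)^\#(b)>1$. On a small ball
$B$ around $b$, $f^m$ has an inverse branch $\psi$ which fixes $b$ and divides
distances by $\sigma$. By (F2), there are $w'\in B$ and $t\ge 0$ with $f^t(w')=w$.
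Here $w'\neq b$ since $w$ is not periodic, and $(f^t)^\#(w')>0$.

Take a ball $B'$ around $w$, with a small radius in $|K^*|$. On $B'$, $f^t$ has an
inverse branch $\theta:B'\to B$ with $\theta(w)=w'$, along which $[\cdot,b]$ and
$(f^t)^\#$ are constant. In isometric coordinates centered at $w$ and $b$, write
$f^s(z)=az^e+\cdots$ with $a\neq 0$. Since $e\neq 0$ in $K$, we can shrink $B'$ so that
the leading terms of $f^s$ and $(f^s)'$ strictly dominate the others. Then
\begin{gather*}
 |f^s(z)|=|a||z|^e\quad\text{and}\quad(f^s)^\#(z)=|ea||z|^{e-1}\quad\text{on }B'.
\end{gather*}
The power series $\psi^N\circ\theta$ has constant absolute value $\sigma^{-N}[w',b]$
on $B'$. For $N\gg 1$, the Newton polygon therefore gives a zero $z_N\in B'$ of
$f^s-\psi^N\circ\theta$, and $|a||z_N|^e=\sigma^{-N}[w',b]$. So $z_N\to w$. The point
$z_N$ is fixed by $f^{t+mN+s}$, and
\begin{gather*}
 (f^{t+mN+s})^\#(z_N)=(f^t)^\#(w')\,\sigma^N|ea||z_N|^{e-1}
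 =\frac{(f^t)^\#(w')\,|e|\,[w',b]}{|z_N|}\to\infty
\end{gather*}
as $N\to\infty$. Hence $z_N\in R(f)$ for $N\gg 1$, and \eqref{eq:density} holds.

The two cases prove the first assertion of Theorem \ref{th:repelling}. They also
show that \eqref{eq:density} always holds if $d(d-1)\neq 0$ in $K$.

\subsection*{The remaining degrees}
Suppose that $d(d-1)=0$ in $K$. Fix $\lambda\in K$ with $|\lambda|>1$, and put
\begin{gather*}
 f(z):=\begin{cases}
 \lambda z+z^d&\text{if }d=1\text{ in }K,\\
 \lambda z/(1+z^d)&\text{if }d=0\text{ in }K.
 \end{cases}
\end{gather*}
In both cases $\deg f=d$ and $f'(z)=f(z)/z$, so every cycle in $K^*$ has
multiplier $1$. The point $0$ is fixed with multiplier $\lambda$, and $\infty$ is
either fixed with multiplier $0$ or mapped to $0$. Thus $R(f)=\{0\}$, and
\eqref{eq:density} fails. \qed

\begin{remark}
Let $\chr K=p>0$. The identity $f'(z)=f(z)/z$ gives two more examples.
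For $|\lambda|>1$, the function $z(\lambda+z^p)/(1+\lambda z^p)$ has exactly the two
repelling periodic points $0$ and $\infty$. So both exceptional values in Theorem
\ref{th:repelling} occur. For $0<|\lambda|<1$, the only attracting cycles of
$\lambda z+z^{p+1}$ are $0$ and $\infty$, although its unique finite critical point,
which has local degree $p$, is mapped to $0$. So the condition on local degrees in
Theorem \ref{th:attracting} cannot be dropped.
\end{remark}

\end{document}
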